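\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\vp}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Hill operators at the critical regularity]
{Spectral gaps and Birkhoff coordinates of Hill operators at the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the direct and inverse spectral theory of self--adjoint Hill operators from potentials in $H^{-1}$ to the scaling--critical order $-3/2$, endpoint included. The potential is written formally as $\vp''+(\vp')^2$. Among all periodic strings, those with $\vp\in H^{1/2}$ are exactly the ones whose actions are summable, and the action--angle variables give a homeomorphism of $H^{1/2}/\R$ onto $\ell^2$. This yields a spectral characterization of the Weil--Petersson class and a continuous KdV flow on the critical space. Below $H^{-1}$ the classical equivalence between smoothness and weighted summability of gap lengths fails, and we find the exact loss.
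\end{abstract}
\maketitle

\section*{Content}
\begin{enumerate}
\item[Section 1] Introduction
\item[Section 2] Preliminaries
\item[Section 3] Estimates of the quasimomentum
\item[Section 4] Basic equation; actions and smoothness
\item[Section 5] Estimates of Green functions and harmonic measures
\item[Section 6] Main result on the inverse problem
\item[Section 7] Estimates of gap lengths $\gamma_n$
\item[Section 8] The KdV flow
\item[Section 9] Comments
\item[References]
\end{enumerate}

\section{Introduction}

The subject of this paper is the Hill operator in factorized form,
\begin{equation}\label{L}
L_\vp\,y=-e^{-\vp}\bigl(e^{2\vp}(e^{-\vp}y)'\bigr)',
\end{equation}
where $\vp$ is real, $\pi$--periodic and $e^{\pm2\vp}\in L^1_{loc}(\R)$. Formally,
\begin{equation}\label{v}
L_\vp=-d^2/dx^2+v,\qquad v=\vp''+(\vp')^2 .
\end{equation}
Up to additive constants, the real periodic potentials $v\in H^{-1}$ are those with $\vp\in H^1$; see \cite{Ko03}. We are interested in $\vp\in H^s$, $1/2\le s<1$. Then $\vp''\in H^{s-2}$ and the square in \eqref{v} has no meaning in general, but \eqref{L} is still a self--adjoint operator with band spectrum. The value $s=1/2$ is the end of the scale. The $H^{1/2}$ seminorm is dilation invariant, and for $s<1/2$ the functions $e^{\pm2\vp}$ need not be integrable.

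The lengths $\gamma_n$ of the spectral gaps behave like moduli of Fourier coefficients of $v$. This principle originates with H.~Hochstadt \cite{Ho}. It was established for Sobolev classes by V.~Marchenko and I.~Ostrovskii \cite{MO} and for analytic potentials by E.~Trubowitz \cite{Tr}. General weights were treated by T.~Kappeler, B.~Mityagin and P.~Djakov \cite{KM,DM06}.

For distributional potentials the operator was studied by A.~Savchuk and A.~Shkalikov \cite{SS} and by R.~Hryniv and Ya.~Mykytyuk \cite{HM}. E.~Korotyaev \cite{Ko03} solved the inverse problem in $H^{-1}$. P.~Djakov and B.~Mityagin \cite{DM}, whose paper is our starting point, proved for real $v=\sum v_ne^{2inx}\in H^{-1}$ that the conditions
$$
(A)\ \ \sum|v_n|^2\,\Omega(n)^2<\infty,\qquad\qquad (B)\ \ \sum\gamma_n^2\,\Omega(n)^2<\infty
$$
are equivalent whenever $n\Omega(n)$ is a sub--multiplicative weight of regular subexponential growth. They also proved a version for complex potentials.

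The complete form of the principle is a nonlinear Fourier transform, the Birkhoff map. T.~Kappeler, C.~M\"ohr and P.~Topalov \cite{KMT} constructed it on $H^{-1}$, and it gives the KdV and mKdV flows for $\vp\in H^1$ \cite{KT1,KT2}. T.~Kappeler and J.~Molnar \cite{KMo} treated mKdV when the Fourier coefficients of $\vp'$ lie in $\ell^p$, $p<\infty$.

In all these settings $\gamma_n=o(n)$, so the $n$--th gap is a perturbation of the double eigenvalue $n^2$ of the free operator. In $H^s$, $s<1$, this is no longer so. Gaps may be much longer than the distance between free eigenvalues, and the reduction to $2\times2$ matrices used in \cite{DM} is not available. Does the spectrum still determine the smoothness, and is there still a nonlinear Fourier transform?

We answer both questions on the whole range $s\ge1/2$. The right quantities are the actions $J_n$, that is, the integrals of the Lyapunov exponent over the gaps with respect to $d\lambda/(2\lambda)$.

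\begin{itemize}
\item For $1/2\le s\le1$ we have $\vp\in H^s$ if and only if $\sum n^{2s-1}J_n<\infty$. No a priori regularity is assumed: one may start from a string with an arbitrary periodic mass measure (Theorem~\ref{thmA}). In particular, a circle homeomorphism is in the Weil--Petersson class if and only if its string has $\sum J_n<\infty$ (Corollary~\ref{WP}).
\item The Birkhoff map is a homeomorphism of $H^s/\R$ onto a weighted $\ell^2$ space for $1/2\le s<1$. At the critical index the target is $\ell^2$ itself (Theorem~\ref{thmB}).
\item For $\Omega(n)=n^{-1-\alpha}$, $0<\alpha\le1/4$, the analogue of $(A)$ is $\vp\in H^{1-\alpha}$. It implies $(B)$, but $(B)$ implies only $\vp\in H^{1-2\alpha}$, and this is optimal (Theorem~\ref{thmC}). So $H^{-1}$ is the exact limit of the theorem of \cite{DM} in the Sobolev scale.
\item The renormalized defocusing mKdV flow of $u=\vp'$ extends continuously to all real $u$ of mean zero in the critical space $H^{-1/2}$ (Theorem~\ref{thmD}).
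\end{itemize}

Two earlier works come closest to the first statement. R.~Bessonov and S.~Denisov \cite{BD} compared the logarithmic integral of the spectral density of a string with the oscillation of its coefficients. R.~Killip, M.~Vi\c san and X.~Zhang \cite{KVZ} recovered subcritical Sobolev norms from a perturbation determinant. Section 4 is in the spirit of both. For comparison with the last statement, well--posedness of mKdV on the line in $H^r$, $r>-1/2$, is proved in \cite{HKV}.

Section 2 collects the classical facts that we use and states the Main Theorem. Its proof occupies Sections 3--6. Sections 7 and 8 contain the applications. Section 9 discusses sharpness and the origin of the tools.

\section{Preliminaries}

We write $\langle f\rangle$ for the mean over $[0,\pi]$ and use the measure $dx/\pi$ in $L^r$--norms. For $\vp=\sum\vp_ne^{2inx}$ we put $\|\vp\|_{H^s}^2=\sum|n|^{2s}|\vp_n|^2$, and $H_0^s$ is the space of real $\vp\in H^s$ with $\langle\vp\rangle=0$. By $\ell^2_r$ we denote the space of complex sequences with $\sum_{n\ge1}n^{2r}|\zeta_n|^2<\infty$.

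A \emph{periodic string} is a system
\begin{equation}\label{string}
f'=ag,\qquad g'=-\lambda bf,
\end{equation}
where $a,b\ge0$ are $\pi$--periodic and locally integrable, $a+b>0$ a.e., and $\langle a\rangle\langle b\rangle>0$. Every equation $-df'(y)=\lambda f\,d\rho(y)$ with a nonzero periodic positive measure $d\rho$ takes this form in a parameter proportional to $y+\rho(y)$. The operator $L_\vp$ corresponds to $a=e^{-2\vp}$, $b=e^{2\vp}$.

Put $T=\langle\sqrt{ab}\rangle$. If $ab>0$ a.e., the change of variable $dX=T^{-1}\sqrt{ab}\,dx$ turns \eqref{string} into the system for $L_\vp$ with $e^{4\vp}=b/a$ and spectral parameter $T^2\lambda$. In this case we call the string \emph{equivalent} to $L_\vp$.

Let $A(\lambda),B(\lambda)$ be the first row of the monodromy matrix of \eqref{string}, and let $\Delta(\lambda)$ be half of its trace. These are entire functions of order at most $1/2$. The spectrum $E=\Delta^{-1}([-1,1])$ is $[0,\infty)$ with the gaps $(\lambda_n^-,\lambda_n^+)$, $n\ge1$, removed. Closed gaps are counted, and if there are finitely many bands the last gap is a half--line. We set
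$$
\gamma_n=\lambda_n^+-\lambda_n^-,\qquad t_n^\pm=(\lambda_n^\pm)^{1/2},\qquad I_n=[t_n^-,t_n^+],\qquad d_n=t_n^+-t_n^- .
$$
The intervals $\pm I_n$ are also called gaps, and the intervals between them bands.

Let $e^{\pi q(z)}$ be the spectral radius of the monodromy matrix at $\lambda=z^2$. The Lyapunov exponent $q$ is continuous and even. It is positive and harmonic in $\C_+$, and on $\R$ it is positive exactly inside the gaps. By M.~Krein's formula for the exponential type \cite{KaKr},
\begin{equation}\label{poisson}
q(x+iy)=Ty+\frac1\pi\int_\R\frac{y\,q(t)\,dt}{(t-x)^2+y^2},\qquad y>0,
\end{equation}
and $t_n^\pm\sim n/T$ if $T>0$. We define the \emph{actions} $J_n$, the total action $J$ and a function $D$ by
\begin{equation}\label{JD}
J_n=\int_{I_n}q(t)\frac{dt}t,\qquad J=\sum_nJ_n,\qquad
D(\kappa)=\frac{q(i\kappa)}\kappa-T=\frac2\pi\int_0^\infty\frac{q(t)\,dt}{t^2+\kappa^2}.
\end{equation}
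The actions do not change when $\lambda$ is rescaled. Since $D$ is non--increasing,
\begin{equation}\label{intD}
\int_0^\infty D(\kappa)\,d\kappa=J,\qquad \kappa D(\kappa)\le J .
\end{equation}

For a sequence $h=(h_n)_{n\ge1}$, $0\le h_n<\infty$, consider the \emph{comb} $\Pi(h)=\C_+\setminus\bigcup_{n\ne0}[n,n+ih_{|n|}]$. Let $k=p+iq$ map $\C_+$ conformally onto $\Pi(h)$, with $k(-\bar z)=-\overline{k(z)}$, $k(0)=0$, $k(i\infty)=i\infty$. We call $h$ \emph{admissible} if $k$ can be normalized by $k(i\kappa)\sim i\kappa$ as $\kappa\to\infty$, and then we always use this normalization. Finite combs (those with finitely many $h_n\ne0$) are admissible, and for them we put $\cM=\int_\R q\,dt$.

The following properties of admissible combs are standard \cite{MO,KK,EY}. The map $k$ is continuous up to $\R$, and $p$ is non--decreasing there. With $I_n=p^{-1}(n)\cap\R$ we have $h_n=\max_{I_n}q$. The function $q(x+iy)$ increases with $y$, formulas \eqref{poisson}--\eqref{intD} apply with $T=1$, and
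\begin{equation}\label{semi}
q(t)\ge\sqrt{(t-t_n^-)(t_n^+-t)},\qquad t\in I_n .
\end{equation}
For combs supported on a fixed finite set, $J_n$ and $d_n$ are continuous functions of $h$.

For $L_\vp$ the zeros $\mu_n$ of $B$ are the Dirichlet eigenvalues. They are simple and $\mu_n\in[\lambda_n^-,\lambda_n^+]$. Put $\sigma_n=1$ if $|A(\mu_n)|<1$ and $\sigma_n=-1$ if $|A(\mu_n)|>1$. At the ends of a gap the two signs are identified. The sequence $(\mu_n,\sigma_n)$ is the \emph{divisor} of $\vp$.

\begin{Proposition}\label{known}
(a) \cite{MO,EY} For every $L_\vp$ there is an admissible comb with $\Delta(z^2)=\cos\pi k(z)$, and $\Im k$ is the Lyapunov exponent.

(b) \cite{MO,Ma} Every finite comb, with any divisor in its gaps, comes from a smooth $\vp$. These \emph{finite--gap} functions are dense in $H_0^r$ for every integer $r\ge2$.

(c) \cite{KaKr} For $L_\vp$, the function $-A/B$ is a Herglotz function with no linear term. It determines the length and the mass distribution of the string, and hence $\vp$.
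\end{Proposition}

Suppose that the $n$--th gap is open. Let $w_n$ be the bounded harmonic function in $\C\setminus E$ with boundary values $1$ on $E\cap[0,\lambda_n^-]$ and $0$ on the rest of $E$. We define the \emph{angles} and the \emph{Birkhoff map} by
\begin{equation}\label{angles}
\theta_n=\pi\sum_{m\ge1}\sigma_mw_n(\mu_m)\pmod{2\pi},\qquad
\cB(\vp)=\bigl(\sqrt{J_n}\,e^{i\theta_n}\bigr)_{n\ge1},
\end{equation}
the $n$--th coordinate being $0$ for a closed gap. Convergence of the series for $\vp\in H^{1/2}$ is proved in Section 5. For smooth $\vp$ the angles are the components of the Abel map, and up to normalization $(J_n,\theta_n)$ are the usual action--angle variables of mKdV; compare \cite{KST}.

The next statement combines Theorems \ref{thmA} and \ref{thmB}.

\medskip
\noindent{\bf Main Theorem.} {\em (a) Let $1/2\le s\le1$. A periodic string satisfies $\sum n^{2s-1}J_n<\infty$ if and only if it is equivalent to $L_\vp$ with $\vp\in H^s$.

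(b) For $1/2\le s<1$ the map $\cB:H_0^s\to\ell^2_{s-1/2}$ is a homeomorphism onto.}

\section{Estimates of the quasimomentum}

In this section all combs are admissible. We start with the effect of shortening the slits.

\begin{Lemma}\label{mono}
Let $0\le\tilde h\le h$. Then $\tilde h$ is admissible, and $\tilde D(\kappa)<D(\kappa)$ for all $\kappa>0$ unless $\tilde h=h$. If $\tilde h_n=h_n$, then $\tilde J_n\ge J_n$ and $\tilde d_n\ge d_n$.
\end{Lemma}

\begin{proof}
Since $\Pi(h)\subset\Pi(\tilde h)$, the map $\chi=\tilde k^{-1}\circ k$ is a symmetric Herglotz function. The quotients $\tilde k(z)/z$ and $\chi(z)/z$ have finite limits at $i\infty$, and their product is $1$. So we can normalize $\tilde k$ to make both limits equal to $1$. Then, with a measure $\varrho\ge0$,
$$
\frac{\chi(z)}z=1+\int_{[0,\infty)}\frac{d\varrho(\xi)}{\xi^2-z^2}.
$$
If $\tilde h\neq h$, then $\varrho\ne0$, so $|\chi(i\kappa)|>\kappa$ and $q(i\kappa)=\tilde q(\chi(i\kappa))>\tilde q(i\kappa)$.

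If $\tilde h_n=h_n>0$, then $\chi$ maps $I_n$ homeomorphically onto $\tilde I_n$, and $\tilde q\circ\chi=q$ there. The measure $\varrho$ vanishes inside $I_n$. Differentiating the formula above, we get $\chi'\ge1$ and $(\chi/t)'\ge0$ inside $I_n$. The first inequality gives $\tilde d_n\ge d_n$. The second gives $\tilde J_n=\int_{I_n}q\,\chi'\chi^{-1}dt\ge J_n$.
\end{proof}

If $J<\infty$, then \eqref{poisson} and symmetry give
\begin{equation}\label{cauchy}
k(z)=z+\frac1\pi\int_\R\frac{q(\xi)}{\xi-z}\,d\xi .
\end{equation}
The mean of the real part of a Cauchy integral $\frac1\pi\int V(\xi)(\xi-z)^{-1}d\xi$ over the real segment with ends $t$ and $t+y$ equals $\int VK_{t,y}\,d\xi$, where
$$
K_{t,y}(\xi)=\frac1{\pi y}\log\Bigl|\frac{\xi-t}{\xi-t-y}\Bigr| .
$$

\begin{Lemma}\label{dev}
Suppose that $J<\infty$, $t\in\R$, $y>0$ and
\begin{equation}\label{y}
\int_\R\frac{q(\xi)\,d\xi}{|\xi-t|+y}\le y .
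\end{equation}
Then, with an absolute constant $C$,
\begin{equation}\label{deveq}
\int_\R q\,|K_{t,\pm y}|\,d\xi\le Cy,\qquad |k(t)-t|\le Cy .
\end{equation}
One may take $y=C_R(1+|t|)^{1/2}$ if $J\le R$, and $y=\cM^{1/2}$ for a nontrivial finite comb.
\end{Lemma}

\begin{proof}
For $|\xi-t|\le2y$ we have $q(\xi)\le q(\xi+iy)\le Cy$ by \eqref{poisson} and \eqref{y}. The integral of $|K_{t,\pm y}|$ over this interval is an absolute constant. Outside it, $|K_{t,\pm y}|\le C/(|\xi-t|+y)$. This proves the first estimate and the bound on $q(t)$.

Since $p$ is monotone, $p(t)$ lies between its means over $[t-y,t]$ and $[t,t+y]$. By \eqref{cauchy}, both means are $t+O(y)$.

Finally, the integral in \eqref{y} is at most $2J(1+|t|/y)$, and for a finite comb it is at most $\cM/y$.
\end{proof}

\begin{Lemma}\label{heights}
(a) For a finite comb,
$$
\sum\min(h_n,h_n^2)\le C\cM,\qquad \sum h_n^2\le C(\cM+\cM^{3/2}).
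$$
(b) If $h_n\le cn$ for all $n$, then the comb $(h_1,\dots,h_N,0,\dots)$ has $\cM\le C(c)N^2D(N)$, where $D$ belongs to $h$.

(c) If $J\le R$, then $h_n\le C_R\sqrt n$ and $\sum_{n\le N}h_n\le C_RN$.
\end{Lemma}

\begin{proof}
(a) Let $V=\Im(k-z)$. On the bands $V=0$, and on the gaps $V=q$, $\partial_yV=-1$. By Green's formula the Dirichlet integral of $V$ over $\C_+$ equals $\cM$. By conformal invariance, so does its Dirichlet integral over $\Pi(h)$.

Along the right side of the $n$--th slit place $\max(1,\lfloor h_n\rfloor)$ disjoint open squares of side $l=\min(1,h_n)$. All these squares are disjoint and lie in $\Pi(h)$. On the left side of each of them $V=\Im k$. By the trace and Poincar\'e inequalities and scaling, each square contributes at least $cl^2$ to the Dirichlet integral. This proves the first inequality. The second follows because $h_n\le C\cM^{1/2}$ by Lemma~\ref{dev}.

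(b) The slits of the truncated comb lie in the disc $|k|\le r=(c+1)N$. The inverse of its conformal map extends by reflection to a univalent function $k+O(1/k)$ in $|k|>r$. The values omitted by such a function lie in $|z|\le2r$. So the gaps of the truncated comb lie in $[-2r,2r]$, and the claim follows from \eqref{JD} and Lemma~\ref{mono}.

(c) By Lemma~\ref{dev}, $|n+iq(t)-t|\le C_R(1+t)^{1/2}$ on $I_n$. Hence $t\le C_Rn$ there and $h_n\le C_R\sqrt n$. Now (a), (b) and \eqref{intD} give $\sum_{n\le N}h_n\le N+C_RN^2D(N)\le C_RN$.
\end{proof}

\section{Basic equation; actions and smoothness}

Consider an arbitrary periodic string at $\lambda=-\kappa^2$, $\kappa>0$. The monodromy matrix has positive entries, so there is a solution with $f,g>0$ and multiplier $e^{\pi q(i\kappa)}$. Write $g=\kappa e^{2\psi}f$, with $\psi$ periodic. Then $(\log f)'=\kappa ae^{2\psi}$ and $(\log g)'=\kappa be^{-2\psi}$, and each of these functions has mean $q(i\kappa)$. Their difference and their sum give the \emph{basic equation} and a formula for $D$:
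\begin{equation}\label{basic}
2\psi'=\kappa\bigl(be^{-2\psi}-ae^{2\psi}\bigr),\qquad
D(\kappa)=\tfrac12\bigl\langle(\sqrt a\,e^{\psi}-\sqrt b\,e^{-\psi})^2\bigr\rangle .
\end{equation}

\begin{Lemma}\label{ac}
If $J<\infty$, then $ab>0$ a.e.
\end{Lemma}

\begin{proof}
The periodic function $r=e^{2\psi}$ satisfies $r'=\kappa(b-ar^2)$. Hence $\min r^2\le\langle b\rangle/\langle a\rangle$ and $r'\le\kappa b$, so $r\le C\kappa$ for $\kappa\ge1$. Interchanging $a$ and $b$, we get $1/r\le C\kappa$. By \eqref{basic},
$$
D(\kappa)\ge\frac c\kappa\int_{\{ab=0\}\cap[0,\pi]}(a+b)\,dx,\qquad\kappa\ge1 .
$$
Since $D$ is integrable, the last integral vanishes.
\end{proof}

For an operator $L_\vp$ put $S(\kappa)=\sum_{n\ge1}|\vp_n|^2\min(1,n^2/\kappa^2)$. Note that $\int_0^\infty S\,d\kappa=\|\vp\|_{H^{1/2}}^2$.

\begin{Proposition}\label{key}
Suppose that $J\le R$ or $\|\vp\|_{H^{1/2}}\le R$. Then both quantities are at most $C_R$. Moreover, $t\asymp n$ on $I_n$, and
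\begin{equation}\label{two}
S(\kappa)\asymp D(\kappa)\asymp\sum_{n\ge1}\frac{J_n}n\min\Bigl(1,\frac{n^2}{\kappa^2}\Bigr),\qquad\kappa>0,
\end{equation}
with constants depending only on $R$.
\end{Proposition}

\begin{proof}
We may assume that $\langle\vp\rangle=0$.

Step 1. With $\eta=\vp-\psi$, the relations \eqref{basic} become
$$
\psi'=\kappa\sinh2\eta,\qquad D(\kappa)=2\langle\sinh^2\eta\rangle .
$$
So $\|\eta\|_{L^2}^2\le D$. Split $\sinh2\eta=F+G$, where $F$ is the part on the set $|\eta|\le1$. Then $\|F\|_{L^2}^2\le CD$ and $\|G\|_{L^1}\le CD$. Since $|\psi_n|=\kappa|F_n+G_n|/(2n)$,
\begin{equation}\label{lower}
S(\kappa)\le CD+C\sum_{n\ge1}\bigl(|F_n|^2+D^2\bigr)\min\Bigl(1,\frac{\kappa^2}{n^2}\Bigr)
\le C(1+\kappa D)D\le C(1+J)D(\kappa).
\end{equation}

Step 2. Let $\eta\in H_0^{1/2}$ be any nonzero function and $\nu=\|\eta\|_{H^{1/2}}^2/\|\eta\|_{L^2}^2$. For $j\ge2$ the Hausdorff--Young and H\"older inequalities give
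$$
\langle\eta^{2j}\rangle\le\Bigl(\sum(|n|+\nu)|\eta_n|^2\Bigr)^j\Bigl(\sum_{n\ne0}(|n|+\nu)^{-\frac j{j-1}}\Bigr)^{j-1}
\le(4j)^j\|\eta\|_{H^{1/2}}^{2j-2}\|\eta\|_{L^2}^2 .
$$
Summing the Taylor series, we obtain
\begin{equation}\label{trud}
\langle\cosh c\eta-1\rangle\le C(c,R)\|\eta\|_{L^2}^2\qquad\text{if }\ \|\eta\|_{H^{1/2}}\le R .
\end{equation}

Step 3. Let $\|\vp\|_{H^{1/2}}\le R$. Put $\chi=\sum_{|n|\le\kappa}\vp_ne^{2inx}$ and $\eta=\vp-\chi$. The vector $Y=(e^\chi f,\kappa^{-1}e^{-\chi}g)^T$ satisfies
$$
Y'=\begin{pmatrix}\chi'&\kappa e^{-2\eta}\\ \kappa e^{2\eta}&-\chi'\end{pmatrix}Y .
$$
The largest eigenvalue of the symmetric part of this matrix bounds $(\log|Y|)'$. It equals
$$
\bigl((\chi')^2+\kappa^2\cosh^22\eta\bigr)^{1/2}\le\kappa\cosh2\eta+(\chi')^2/(2\kappa).
$$
Taking means and using \eqref{trud}, we get
\begin{equation}\label{upper}
D(\kappa)\le\langle\cosh2\eta-1\rangle+\|\chi'\|_{L^2}^2/(2\kappa^2)\le C_RS(\kappa).
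\end{equation}

Step 4. Integration of \eqref{lower} and \eqref{upper} in $\kappa$ shows that each of $J$, $\|\vp\|_{H^{1/2}}$ is bounded in terms of the other. So $S\asymp D$ under either hypothesis.

By \eqref{trud}, $\langle e^{\pm2\vp}\rangle\le C_R$, and hence $|\Delta(\lambda)-1|\le C_R|\lambda|$ for $|\lambda|\le1$. As $\Delta(\lambda_1^-)=-1$, we get $t_1^-\ge c_R>0$. Together with Lemma~\ref{dev} this gives $t\asymp n$ on $I_n$. The second equivalence in \eqref{two} now follows from \eqref{JD}.
\end{proof}

Call a positive weight $\omega$ \emph{moderate} if $\omega(n)$ is non--decreasing and $\omega(n)/n$ is non--increasing. Then $\omega(n)^2$ is within a factor $2$ of a non--decreasing concave function of $n^2$. Such a function has the form $c_0+c_1n^2+\int\min(1,n^2/\kappa^2)\,d\varrho(\kappa)$ with $c_0,c_1,\varrho\ge0$; see \cite[Section 5.4]{BL}. We integrate \eqref{two} against $\varrho$, and let $\kappa\to0$ and $\kappa\to\infty$ for the first two terms. Under the hypothesis of Proposition~\ref{key} this gives
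\begin{equation}\label{weighted}
\sum_{n\ge1}|\vp_n|^2\omega(n)^2\asymp\sum_{n\ge1}\frac{J_n}n\,\omega(n)^2
\end{equation}
for all moderate weights, with constants depending only on $R$.

\begin{Theorem}\label{thmA}
Let $\omega$ be a moderate weight with $\inf\omega(n)/\sqrt n>0$, for example $\omega(n)=n^s$, $1/2\le s\le1$. A periodic string satisfies $\sum J_n\omega(n)^2/n<\infty$ if and only if it is equivalent to $L_\vp$ with $\sum_{n\ge1}|\vp_n|^2\omega(n)^2<\infty$.
\end{Theorem}

\begin{proof}
The first condition implies $J<\infty$, so by Lemma~\ref{ac} the string is equivalent to some $L_\vp$. The second implies $\vp\in H^{1/2}$. In both cases \eqref{weighted} applies.
\end{proof}

The Weil--Petersson homeomorphisms of the circle form a group \cite{TT}. By a theorem of Y.~Shen \cite{Sh}, they are the absolutely continuous increasing homeomorphisms $\rho$ with $\log\rho'\in H^{1/2}$.

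\begin{Corollary}\label{WP}
An increasing homeomorphism $\rho$ of $\R/\pi\mathbb Z$ belongs to the Weil--Petersson class if and only if the string $-df'(y)=\lambda f\,d\rho(y)$ has $\sum J_n<\infty$.
\end{Corollary}

\begin{proof}
If $J<\infty$, then $dy=Te^{-2\vp}dX$ and $d\rho=Te^{2\vp}dX$ with $\vp\in H^{1/2}$. So $X\mapsto y$ and $X\mapsto\rho$ are in the group, and therefore so is $y\mapsto\rho$.

Conversely, if $\rho$ is in the group, then so are $X(y)=T^{-1}\int_0^y\sqrt{\rho'}$ and its inverse. Hence $-2\vp=\log(dy/dX)-\log T$ lies in $H^{1/2}$, and $J<\infty$.
\end{proof}

\section{Estimates of Green functions and harmonic measures}

Let $\vp\in H_0^{1/2}$ and $J\le R$. Let $G(\lambda,\mu)$ be the Green function of $\C\setminus E$, with singularity $-\log|\lambda-\mu|$ and with $G=0$ for $\mu\in E$.

A function $U(z)$ on $\overline{\C_+}$ with $U(-\bar z)=U(z)$ may be regarded as a function of $\lambda=z^2$. If it is superharmonic in $\C_+$, smooth up to the open gaps and has $\partial_yU\le0$ on them, then it is superharmonic in $\C\setminus E$. Our barriers are built from the Poisson integral $U_\kappa$ of $q(t)/(t^2+\kappa^2)$.

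\begin{Lemma}\label{green}
There is $\kappa_0=\kappa_0(R)\ge1$ such that, for $\kappa\ge\kappa_0$,
\begin{gather}
-\partial_yU_\kappa\ge\frac1{2(t^2+\kappa^2)}\quad\text{inside the gaps},\label{barrier}\\
\sum_{m\ge1}G(-\kappa^2,\mu_m)\le C_R .\label{widom}
\end{gather}
Moreover, if the $n$--th gap is open, then
\begin{equation}\label{wn}
w_n(t^2)\le C_R\,n\,q(t)/t^2\qquad\text{for }\ t\ge C_Rn .
\end{equation}
\end{Lemma}

\begin{proof}
Put $\beta=1+D(\kappa)$, so that $k(i\kappa)=i\beta\kappa$ and $1\le\beta\le1+R/\kappa$. The function
$$
F(z)=\frac{k(z)-\beta z}{z^2+\kappa^2}
$$
is analytic in $\C_+$. It belongs to the Smirnov class, because $k$ is a Herglotz function, and it is bounded on $\R$ by Lemma~\ref{dev}. So it is bounded, and $\Im F=U_\kappa$. On a gap $p$ is constant, and
$$
-\partial_yU_\kappa=-\partial_t\Re F=\frac{\beta\kappa^2+(2-\beta)t^2+2t(p-t)}{(t^2+\kappa^2)^2}.
$$
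Since $|p-t|\le C_R(1+|t|)^{1/2}$, this gives \eqref{barrier} for large $\kappa$.

The function $G_0=\log|(z+i\kappa)/(z-i\kappa)|$ has $\partial_yG_0=2\kappa/(t^2+\kappa^2)$ on $\R$. Hence $G_0+4\kappa U_\kappa$ is a non--negative superharmonic function in $\C\setminus E$ with a logarithmic pole at $-\kappa^2$. It majorizes the Green function, so
$$
G(-\kappa^2,t^2)\le\frac{4\kappa\,q(t)}{t^2+\kappa^2}.
$$
Thus the sum in \eqref{widom} is at most $C_R\sum\kappa h_m/(m^2+\kappa^2)$, which is bounded by Lemma~\ref{heights}(c).

Finally, fix a smooth even function $\chi\ge0$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Take $\kappa=\max(\kappa_0,t_n^-)\le C_Rn$. The Poisson integral $P$ of $\chi(t/\kappa)$ has $\partial_yP\le C\kappa/(t^2+\kappa^2)$ on $\R$. So $P+2C\kappa U_\kappa$ is superharmonic in $\C\setminus E$ and majorizes $w_n$. At points $t\ge2\kappa$ this is \eqref{wn}.
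\end{proof}

By \eqref{wn} and Lemma~\ref{heights}(c),
\begin{equation}\label{tail}
\sum_{m>N}w_n(\mu_m)\le C_R\,n/N,\qquad N\ge C_Rn .
\end{equation}
Hence the angles \eqref{angles} are well defined.

\begin{Lemma}\label{cont}
Let $\vp^{(j)}\to\vp$ in $H_0^{1/2}$. Then $\lambda_n^\pm$, $\mu_n$, $J_n$, $D(\kappa)$ and each coordinate of $\cB(\vp^{(j)})$ converge to those of $\vp$, and $p,q$ converge locally uniformly on $\R$. If $J_n(\vp)>0$, then the functions $w_n$ converge locally uniformly in $\C$ and, for large $j$, are uniformly H\"older continuous on compact sets.
\end{Lemma}

\begin{proof}
By \eqref{trud}, $e^{\pm2\vp^{(j)}}\to e^{\pm2\vp}$ in $L^1$. So the monodromy matrices converge locally uniformly in $\lambda$. The zeros of $\Delta^2-1$ and $B$ lie in $[0,\infty)$, and Hurwitz's theorem gives convergence of $\lambda_n^\pm$ and $\mu_n$. Convergence of $q$, $p$, $J_n$ and $D$ follows. If $J_n(\vp)=0$, the $n$--th coordinate tends to zero.

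Let $J_n(\vp)>0$. In a fixed disc and for large $j$, the bands and the $n$--th gap have lengths bounded below. Comparison with the harmonic measure of a slit gives $|w_n(\lambda)-w_n(\lambda')|\le C|\lambda-\lambda'|^{1/2}$ for $\lambda'\in E$. Interior gradient estimates extend this to all $\lambda'$ in the disc. Every subsequential limit solves the bounded Dirichlet problem that defines $w_n$ for $\vp$, so the whole sequence converges.

If the limit $\mu_m$ lies inside a gap, then $\sigma_m$ is eventually constant. Otherwise $w_n(\mu_m)\in\{0,1\}$, and the sign does not matter modulo $2\pi$. So each term of \eqref{angles} converges modulo $2\pi$, and \eqref{tail} completes the proof.
\end{proof}

\section{Main result on the inverse problem}

In the next two propositions $\vp,\tilde\vp\in H_0^{1/2}$.

\begin{Proposition}\label{act}
If $J_n=\tilde J_n$ for all $n$, then $\Delta=\tilde\Delta$.
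\end{Proposition}

\begin{proof}
Let $\hat h=\min(h,\tilde h)$. Each $\hat h_n$ equals $h_n$ or $\tilde h_n$, so Lemma~\ref{mono} gives $\hat J_n\ge J_n$ for all $n$. Hence $\int\hat D\ge\int D$. The last integral is finite, and $\hat D<D$ unless $\hat h=h$. Therefore $\hat h=h$, and in the same way $\hat h=\tilde h$.
\end{proof}

\begin{Proposition}\label{ang}
If $\Delta=\tilde\Delta$ and $\theta_n=\tilde\theta_n$ for every open gap, then $\vp=\tilde\vp$.
\end{Proposition}

\begin{proof}
Step 1. Let $\Psi$ be analytic in $\C\setminus[0,\infty)$ and real on $(-\infty,0)$, with
$$
2\Re\Psi(\lambda)=\sum_m\bigl(\sigma_mG(\lambda,\mu_m)-\tilde\sigma_mG(\lambda,\tilde\mu_m)\bigr).
$$
By \eqref{widom} and Harnack's inequality, the tails of this series tend to zero uniformly on bounded sets. Near $E$ we use here the boundary form of the inequality in a half--disc, after taking a square root at the end of a band. So $\Re\Psi$ vanishes continuously on $E$.

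Follow the conjugate function of $G(\cdot,\mu)$ along the upper side of the real axis. On the bands it decreases by $\pi$ times harmonic measure at $\mu$, and it jumps by $\pi$ at $\mu$. At a point $\lambda$ inside the $n$--th gap it therefore equals $\pi(\mathbf 1_{\mu<\lambda}-w_n(\mu))$. This formula is also correct for $\mu\in E$. Since $\theta_n=\tilde\theta_n$, we get there
$$
2\Im\Psi(\lambda+i0)\equiv\pi\,\#\{m:\mu_m<\lambda\}+\pi\,\#\{m:\tilde\mu_m<\lambda\}\pmod{2\pi}.
$$
Thus, inside the gaps, $e^{2\Psi}$ is real and has the sign of $B\tilde B$.

Step 2. The function $\Gamma=B/\sqrt{\Delta^2-1}$, positive on $(-\infty,0)$, is twice the value at $(0,0)$ of the resolvent kernel of the string on the line. So it maps $\C\setminus[0,\infty)$ into $\C\setminus(-\infty,0]$. Put
$$
F=(\Gamma\tilde\Gamma)^{1/2}\sinh\Psi .
$$
Inside the gaps $\Gamma\tilde\Gamma e^{\pm2\Psi}>0$, apart from the points of the divisors. Inside the bands $\Gamma\tilde\Gamma<0$ and $\Psi$ is purely imaginary. So the boundary values of $F$ are real, and $F$ extends analytically across $\R$ outside a discrete set.

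At an interior point $\mu_m$ of a gap, $|\Gamma|^{1/2}e^{G(\cdot,\mu_m)/2}$ is bounded, and likewise for $\tilde\mu_m$. At an end $\lambda_*$ of a band, $F=O(|\lambda-\lambda_*|^{-1/2})$; here we use that $B$ and $\tilde B$ vanish at closed gaps. All singularities are therefore removable, and $F$ is entire.

Step 3. The function $|\Re\Psi|$ has the positive harmonic majorant $\sum_m(G(\cdot,\mu_m)+G(\cdot,\tilde\mu_m))$ in $\C\setminus[0,\infty)$. Hence $F(z^2)$ is of bounded type in both half--planes. By \eqref{widom}, $\sinh\Psi$ is bounded as $\lambda\to-\infty$.

Let $(f_1,g_1)$ solve \eqref{string} with initial value $(1,0)$. As $\lambda\to-\infty$ we have $f_1\ge1$ and $f_1(x)\to\infty$ for $x>0$, so
$$
0<\Gamma\le\frac{4B}A=4\int_0^\pi\frac{a\,dx}{f_1^2}\to0 .
$$
Thus $F(z^2)\to0$ along the imaginary axis. By Krein's theorem \cite[Lecture 16]{Le}, an entire function of bounded type in both half--planes has exponential type, and its type is determined by its growth on that axis. So $F(z^2)$ has type zero. Being bounded on a line, it is constant, and hence $F=0$.

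It follows that $\Re\Psi=0$. Comparing poles, we see that in each open gap either $(\mu_n,\sigma_n)=(\tilde\mu_n,\tilde\sigma_n)$, or both $\mu_n$ and $\tilde\mu_n$ are endpoints. Different endpoints would give $\theta_n-\tilde\theta_n\equiv\pi$. So the divisors coincide.

Step 4. Add a constant to $\tilde\vp$ so that $B(0)=\int_0^\pi e^{-2\vp}dx$ equals $\tilde B(0)$. This changes neither $\tilde\Delta$ nor the divisor. By Hadamard's theorem $B=\tilde B$. Since $A+1/A=2\Delta$ at $\mu_n$, the signs give $A(\mu_n)=\tilde A(\mu_n)$. The meromorphic Herglotz functions $-A/B$ and $-\tilde A/\tilde B$ then have the same poles and residues, no linear terms, and the same value at $0$. They coincide, and Proposition~\ref{known}(c) finishes the proof.
\end{proof}

We shall use twice the following topological fact.

\smallskip
$(*)$ \emph{Let $f$ be a continuous proper map of $[0,\infty)^L$ into itself such that $f_n(h)=0$ if and only if $h_n=0$. Then $f$ is onto.}
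\smallskip

\noindent Indeed, the linear homotopy from $f$ to the identity is proper and preserves the boundary. So $f$ has degree one at interior points, and its range is closed.

\begin{Theorem}\label{thmB}
For $1/2\le s<1$ the map $\cB$ is a homeomorphism of $H_0^s$ onto $\ell^2_{s-1/2}$. In particular, every summable non--negative sequence is the sequence of actions of some $\vp\in H_0^{1/2}$, and the functions in $H^s_0$ with a given discriminant form a compact torus.
\end{Theorem}

\begin{proof}
By Theorem~\ref{thmA} and Propositions \ref{act} and \ref{ang}, $\cB$ maps $H_0^s$ injectively into $\ell^2_{s-1/2}$.

By Proposition~\ref{key} and \eqref{weighted}, a set $X\subset H_0^s$ is bounded if and only if $\cB(X)$ is bounded. The weights $\omega_K(n)=n^s\min(1,n/K)^{1-s}$ are moderate. A bounded set $X$ is precompact if and only if $\sup_X\sum|\vp_n|^2\omega_K(n)^2\to0$ as $K\to\infty$. The same criterion holds for $\cB(X)$, with $J_n/n$ in place of $|\vp_n|^2$. So \eqref{weighted} shows that
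\begin{equation}\label{compact}
X\ \text{is precompact}\iff\cB(X)\ \text{is precompact}.
\end{equation}
Together with Lemma~\ref{cont}, this implies that $\cB$ is continuous and proper. Hence it is a homeomorphism onto a closed set.

It remains to show that the range contains every finitely supported sequence. On combs with a fixed finite support, the map $h\mapsto(J_n)$ is proper by Lemma~\ref{heights}(c). By $(*)$ the actions can be prescribed. If the resulting comb has $L$ open gaps, its divisors form an $L$--dimensional torus, and each of them is realized, by Proposition~\ref{known}(b). The angles map this torus continuously into $(\R/2\pi\mathbb Z)^L$, and injectively by Proposition~\ref{ang}. By invariance of domain this map is onto.
\end{proof}

\section{Estimates of gap lengths $\gamma_n$}

\begin{Theorem}\label{thmC}
Let $L_\vp$ be any operator \eqref{L}, and consider the condition
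\begin{equation}\label{gam}
\sum\gamma_n^2\,n^{-2-2\alpha}<\infty .
\end{equation}
(a) If $0<\alpha\le1/2$ and $\vp\in H^{1-\alpha}$, then \eqref{gam} holds.

(b) If $0<\alpha\le1/4$ and \eqref{gam} holds, then $\vp\in H^{1-2\alpha}$.

(c) For each $0<\alpha\le1/4$ there is $\vp$ satisfying \eqref{gam} which lies in no space $H^s$ with $s>1-2\alpha$.
\end{Theorem}

\begin{proof}
Since $t_n^\pm\sim n$, condition \eqref{gam} means that $\sum d_n^2n^{-2\alpha}<\infty$.

(a) By \eqref{semi}, $d_n^2\le CnJ_n$. Apply Theorem~\ref{thmA}.

(b) Constants may depend on $\vp$ and $\alpha$. By Harnack's inequality, $q(t)\le q(t+it)\le Cq(it)\le Ct$ for $t\ge t_1^-$. So $h_n\le Cn$ and Lemma~\ref{heights}(b) applies. Let $N$ run over $1,2,4,\dots$. Choose an integer $c$ such that $I_n$ meets $[0,N]$ only if $n\le cN$, and put
$$
m(N)=1+N^2D(N),\qquad\delta(N)^2=\sum_{n\le cN}d_n^2 .
$$
Then $\sum_NN^{-2\alpha}\delta(N)^2<\infty$. By the Cauchy inequality and Lemma~\ref{heights}(a),(b),
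\begin{equation}\label{boot}
\int_0^Nq\,dt\le\sum_{n\le cN}d_nh_n\le C\delta(N)\,m(N)^{3/4}.
\end{equation}
By \eqref{JD}, uniformly for $4\alpha\le\beta\le15/8$,
$$
X_\beta:=\sum_NN^{-\beta}m(N)\asymp1+\int_0^\infty q\,t^{-\beta}dt\asymp1+\sum_NN^{-\beta}\int_0^Nq\,dt .
$$
If $m(N)=O(N^b)$, then \eqref{boot} gives $X_\beta<\infty$ for $\beta>\alpha+3b/4$, and so $m(N)=O(N^\beta)$. Starting from $b=2$ and iterating, we get $X_\beta<\infty$ for all $\beta>4\alpha$. Now H\"older's inequality in \eqref{boot} yields
$$
X_\beta\le C+C\Bigl(\sum_NN^{-4\alpha}\delta(N)^4\Bigr)^{1/4}X_\beta^{3/4}.
$$
Hence $X_\beta$ stays bounded as $\beta\downarrow4\alpha$. Thus $\sum n^{1-4\alpha}J_n<\infty$, and Theorem~\ref{thmA} applies.

(c) For a finite comb $\cM\le2\sum d_nh_n$, so Lemma~\ref{heights}(a) gives
$$
\cM\le C\bigl(\|d\|_{\ell^2}^2+\|d\|_{\ell^2}^4\bigr).
$$
Since $h_n\le C\cM^{1/2}$, the map $h\mapsto d$ is proper on combs with a fixed finite support. By $(*)$ it is onto.

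For large $j$ put $N_j=4^j$ and $L_j=\lfloor N_j^{2\alpha}j^{-2}\rfloor$. Let $h^{(j)}$ be a comb with $d_n=2$ on the block $N_j\le n<N_j+L_j$ and $d_n=0$ elsewhere. It has $\cM\le CL_j^2$. Across the block $t-p(t)$ increases by at least $L_j$, so Lemma~\ref{dev} gives $\cM\ge cL_j^2$. By the same lemma, its open gaps lie at $|t|=N_j+O(L_j)$. Therefore
$$
J^{(j)}\le CL_j^2/N_j\le Cj^{-4},\qquad D^{(j)}(N_j)\ge cL_j^2/N_j^2 .
$$
Take finite--gap functions whose combs are the partial sums of $\sum_jh^{(j)}$. By Lemma~\ref{mono}, their actions are dominated by one summable sequence. They also satisfy $d_n\le2$, and $D\ge D^{(j)}$ for each block that is present.

By \eqref{compact}, a subsequence converges to some $\vp\in H_0^{1/2}$. By Lemma~\ref{cont}, $\vp$ has $d_n\le2$ on the blocks and $d_n=0$ elsewhere, so \eqref{gam} holds. Moreover $D(N_j)\ge cN_j^{4\alpha-2}j^{-4}$. If $\vp\in H^s$ with $s\le1$, then $D(\kappa)=O(\kappa^{-2s})$ by \eqref{two}. Hence $s\le1-2\alpha$.
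\end{proof}

\section{The KdV flow}

Consider the renormalized defocusing mKdV equation for $u=\vp_x$,
\begin{equation}\label{mkdv}
u_\tau+u_{xxx}=6\bigl(u^2-\langle u^2\rangle\bigr)u_x .
\end{equation}
For a smooth solution, $v=u_x+u^2$ is a solution of the KdV equation $v_\tau+v_{xxx}=6vv_x$ evaluated at $x-6\langle v\rangle\tau$. We first compute the frequencies of \eqref{mkdv} for finite--gap $\vp$.

Let $\Lambda(z)=4z^3+O(1/z)$ be the Abelian integral which is analytic in $\C_+$, real on the bands, vanishes at $0$ and has constant real part on each gap. The Abel map linearizes translations and the KdV flow, with velocities given by the periods of $dk$ and $d\Lambda$ \cite{DMN}. In our notation, for a KdV solution $v$ the angles of $v(\cdot+x,\tau)$ are
$$
\theta_n+2nx+2\tau\Re\Lambda|_{I_n}.
$$

Fix an open gap $I_n$. Write $w(t)=w_n(t^2)$ and $W(z)=\frac1\pi\int_\R w(\xi)(\xi-z)^{-1}d\xi$. Since $w_n$ is harmonic across the gaps, $\Re W$ is constant on each of them. By Cauchy's theorem and integration by parts,
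\begin{equation}\label{recip}
\int_\R\Im F_1\,d\Re F_2=\int_\R\Im F_2\,d\Re F_1
\end{equation}
for the functions used below. They are analytic in $\C_+$, are $O(1/z)$, and have finitely many square root branch points on $\R$.

Take $F_1=W$, and $F_2=k-z$ or $F_2=\Lambda-4z^3$. The right side of \eqref{recip} vanishes, and we get
$$
n=\int_0^\infty w\,dt,\qquad\Re\Lambda|_{I_n}=12\int_0^\infty t^2w\,dt .
$$
Comparing \eqref{cauchy} with $k=z-\langle v\rangle/(2z)+\cdots$, we find $\langle v\rangle=\frac4\pi\int_0^\infty q\,dt$. So under \eqref{mkdv} the angle $\theta_n$ moves with velocity
\begin{equation}\label{nu}
\nu_n=24\int_0^\infty V\,dt,\qquad V=t^2w-c_nq,\qquad c_n=2n/\pi .
\end{equation}

The integral $\int q\,dt$ is infinite for $\vp\notin H^1$, so we have to extract a cancellation in \eqref{nu}. Put
$$
Z(z)=z^2W(z)+c_n\bigl(2z-k(z)\bigr).
$$
Then $Z=O(1/z)$ and $\Im Z=V$ on $\R$, so $Z$ is the Cauchy integral of $V$. On the gaps
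\begin{equation}\label{Z}
(\Re Z)'=2t\Re W+2c_n=\frac2t\bigl(\Re Z+c_n(p-t)\bigr).
\end{equation}
Integrating $(k-z)^2/z$ over $\R$, we see that $\int_0^\infty(p-t)q\,dt/t=0$. Hence \eqref{recip} with $F_1=Z$ and $F_2=k-z$ gives
\begin{equation}\label{nu2}
\nu_n=24\int_0^{t_n^-}t^2\,dp-48\int_0^\infty\Re Z(t)\,q(t)\frac{dt}t .
\end{equation}

\begin{Lemma}\label{freq}
If finite--gap functions $\vp^{(j)}$ converge in $H_0^{1/2}$ to $\vp$ and $J_n(\vp)>0$, then $\nu_n(\vp^{(j)})$ converges.
\end{Lemma}

\begin{proof}
We take $j$ large and omit it from the notation. Constants do not depend on $j$.

By Lemma~\ref{cont}, \eqref{wn} and Privalov's theorem on Cauchy integrals of H\"older functions, $Z$ converges locally uniformly on $\R$. The first integral in \eqref{nu2} converges by Lemma~\ref{cont}. The functions $q/t\ge0$ converge pointwise, and by Theorem~\ref{thmB} their integrals $J$ converge to that of the limit. So they converge in $L^1(0,\infty)$. It therefore suffices to bound $\Re Z$ on $\R$ uniformly in $j$.

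Put $Q=1+\sup_\R(1+|t|)^{-1/2}|\Re Z(t)|$, which is finite for each $j$. By \eqref{Z} and Lemma~\ref{dev},
\begin{equation}\label{Zgap}
|\partial_y\Im Z|=|(\Re Z)'|\le CQ|t|^{-1/2}\quad\text{inside the gaps}.
\end{equation}
Let $U=\int_{\kappa_0}^\infty\kappa^{1/2}U_\kappa\,d\kappa$. On $\R$ we have $U\le Cq|t|^{-1/2}$, and by \eqref{barrier} $-\partial_yU\ge c|t|^{-1/2}$ inside the gaps. So for a large constant $C$ the functions $CQU+\lambda_n^-w_n\pm\Im Z$ are superharmonic in $\C\setminus E$. They are bounded, and non--negative on $E$, hence non--negative everywhere. With \eqref{wn} this gives, for some $t_0$,
\begin{equation}\label{Vb}
|V(t)|\le CQ\,q(t)|t|^{-1/2}\quad(|t|\ge t_0),\qquad |V(t)|\le C\quad(|t|\le t_0).
\end{equation}
In particular, $\int_{-t}^t|V|\,d\xi\le CQt^{1/2}$ for $t\ge1$.

Let $t$ be large, and let $y\asymp t^{1/2}$ be as in Lemma~\ref{dev}. We split the following integrals at $|\xi|=t/2$. By \eqref{Vb} and \eqref{deveq}, the mean of $\Re Z$ over $[t,t+y]$ is bounded by
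$$
\int|V||K_{t,y}|\,d\xi\le CQt^{-1/2}y+CQt^{-1/2}\le CQ .
$$
At an interior point $x\in[t,t+y]$ of a band we have $p'(x)=1+\frac1\pi\int q(\xi)(\xi-x)^{-2}d\xi$, and therefore
$$
|Z'(x)|\le\frac1\pi\int\frac{|V(\xi)|\,d\xi}{(\xi-x)^2}\le CQt^{-1/2}p'(x).
$$
Together with \eqref{Zgap}, this bounds the variation of $\Re Z$ on $[t,t+y]$ by
$$
CQt^{-1/2}\bigl(y+p(t+y)-p(t)\bigr)\le CQ .
$$
Since $\Re Z$ is odd, $|\Re Z(t)|\le CQ$ for all large $|t|$. Consequently $Q\le1+\max_{|t|\le t_1}|Z|+Q/2$ for a sufficiently large fixed $t_1$. So $Q$, and then $\Re Z$, are uniformly bounded.
\end{proof}

\begin{Theorem}\label{thmD}
The flow of \eqref{mkdv} on smooth real $\pi$--periodic functions of mean zero extends uniquely to a jointly continuous flow $\R\times H_0^{-1/2}\to H_0^{-1/2}$. It preserves the spectrum of $L_\vp$, $\vp'=u$, and all its orbits are almost periodic in $H_0^{-1/2}$.
\end{Theorem}

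\begin{proof}
By Lemma~\ref{freq} and Theorem~\ref{thmB}, $\nu_n$ extends from finitely supported sequences to a continuous function on $\{\zeta\in\ell^2:\zeta_n\ne0\}$. It depends only on the moduli $|\zeta_m|$. Define a flow by $\zeta_n\mapsto e^{i\nu_n\tau}\zeta_n$, zero coordinates being fixed. Each coordinate is continuous in $(\tau,\zeta)$, also where it vanishes, and all moduli are preserved. Hence the flow is jointly continuous on $\ell^2$, with almost periodic orbits.

Transfer it to $H_0^{-1/2}$ by the homeomorphism $\zeta\mapsto(\cB^{-1}\zeta)'$. It agrees with \eqref{mkdv} on finite--gap data. By Proposition~\ref{known}(b) and continuous dependence in Sobolev spaces of high order, it agrees with \eqref{mkdv} on all smooth data. Uniqueness follows from density, and conservation of the spectrum from Proposition~\ref{act}.
\end{proof}

\section{Comments}

1. Both implications in part (a) of the Main Theorem fail for every $s<1/2$. There are functions $\vp\in H^s$ with $e^{2\vp}\notin L^1$, and these define no string. In the other direction, a homogeneous string with one point mass added in each period has $\Delta(z^2)=\cos\pi z-cz\sin\pi z$. Then $q(t)=O(\log t)$, so $\sum n^{2s-1}J_n<\infty$ for all $s<1/2$, although this string is not equivalent to any $L_\vp$. Finiteness of $J$ is also exactly what the proof of Proposition~\ref{act} uses.

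2. Several tools are borrowed. Combs were brought into the subject in \cite{MO}, and comparison of combs by subordination is a standard device; see \cite{GT,KK}. The Dirichlet integral in Lemma~\ref{heights} comes from \cite{KK}. Unweighted estimates between $\cM$, $\|h\|_{\ell^2}$ and $\|d\|_{\ell^2}$ are due to Korotyaev \cite{Ko96}. Inequality \eqref{trud} is a form of Trudinger's inequality; see \cite{Oz}. The expression of the Abel map through harmonic measures is that of M.~Sodin and P.~Yuditskii \cite{SY}, who proved its injectivity for homogeneous spectra of finite total gap length. We assume neither property, and use \eqref{widom} instead.

3. The proofs rely on self--adjointness and give no analogue of the results of \cite{DM} for complex potentials. We prove that $\cB$ is a homeomorphism and make no claim about its differentiability for $s<1$. The solutions in Theorem~\ref{thmD} are the unique limits of smooth solutions, as in \cite{KT1,KT2}.

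\end{document}
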